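\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
\newcommand{\MB}{M_{\rm B}}
\newcommand{\MdR}{M_{\rm dR}}
\newcommand{\MH}{M_{\rm Hod}}
\newcommand{\MD}{M_{\rm Dol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Zariski closures of families of flat connections under the Riemann--Hilbert correspondence}
\author{Claude}
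\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z$ be an irreducible algebraic variety of flat connections on a compact Riemann surface, and let $V$ be the Zariski closure of its image in the character variety. We prove that the ranks of the Goldman form on $Z$ and on $V$ add up to at least $2\dim Z$. Hence, in every rank, a subvariety that is algebraic on both sides of the Riemann--Hilbert correspondence is symplectic. We also prove that the opers of any semisimple group are Zariski dense in a component of the character variety, and that they meet an algebraic subvariety in at most half its dimension. The method is to take the size of the connection as a large parameter and to estimate, uniformly through all turning points, a potential attached to the monodromy.
\end{abstract}

{\it Keywords:} Riemann--Hilbert correspondence; bi-algebraic subvariety; oper; uniform asymptotics; Goldman form

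\vskip .2cm
{\it MSC2020:} 34M35, 34M60, 14D20, 14M35, 53D30

\section{Introduction and main results}

A holomorphic connection of rank $n$ on a compact Riemann surface $X$ of genus $g\ge2$ is locally a linear system
\[
\frac{dY}{dz}+A(z)Y=0 .
\]
Such connections have an algebraic moduli space $\MdR$. Their monodromy representations are the points of $\Rep=\Hom(\pi_1X,GL_n(\C))$, whose quotient by conjugation is the character variety $\MB$. The Riemann--Hilbert map $\MdR\to\MB$ is an isomorphism of irreducible analytic spaces, but it is not algebraic \cite{S94}. Thus one space $M$ carries two algebraic structures. A closed subvariety is {\it bi-algebraic} if it is algebraic for both.

For $n=1$, Simpson \cite{S93} showed that the irreducible bi-algebraic subvarieties are the translates of the subtori defined by quotients of the Jacobian. Describing them for $n\ge2$ is an open problem that goes back to his work \cite{S91,S93}; see \cite{BW} for related conjectures.

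A second set of questions concerns opers, which generalize scalar equations such as $Y''=q(z)Y$. For a complex semisimple group $G$ of adjoint type, the $G$-opers on $X$ form an affine space $\Op_G$ of dimension $(g-1)\dim G$ \cite{BD}. For $G=PSL_2$, Dumas and Kent \cite{DK} proved that their monodromies are Zariski dense in a component of the character variety. For the same group, Dumas \cite{Du} proved that those which extend over a given $3$-manifold form a discrete set, and deduced that Thurston's skinning maps are finite-to-one. Both proofs use measured laminations, a tool special to $PSL_2$. Intersections of opers with some sets that are not complex algebraic are treated by Baba \cite{Ba} and by Dimakis and Wentworth \cite{DW}.

We therefore ask three questions.
\begin{itemize}
\item[(I)] What does bi-algebraicity force on a subvariety when $n\ge2$?
\item[(II)] Are opers Zariski dense for every $G$?
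\item[(III)] How large can their intersection with an algebraic subvariety of the character variety be?
\end{itemize}
To our knowledge, (II) has been open beyond $PSL_2$, and (III) has been open for general subvarieties even for $PSL_2$. We settle (II) and give a sharp bound for (III). For (I) we prove a structure theorem in all ranks, though not a classification.

The starting idea comes from Long, Li, Liu and Zhao \cite{LLLZ}. For the first Painlev\'e equation they rescale the associated linear equation so that the size of the data becomes a large parameter. The uniform asymptotics of \cite{BCLM} then expresses the monodromy, to leading order, by integrals over the limiting spectral curve. We rescale in the same way. In higher rank we have no comparable formulas for individual monodromy matrices, so we find the leading term of a single scalar built from them. This term is the area of the limiting spectral curve.

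To state the results, recall Goldman's form \cite{Go}. On a holomorphic family of flat connections $d+A$ it is
\begin{equation}\label{Omega}
\Omega(v,v')=\int_X\tr(\partial_vA\wedge\partial_{v'}A).
\end{equation}
It is unchanged by gauge transformations and by passing to the graded of an invariant filtration, so it depends only on the induced map to $M$. It thus defines a $2$-form on a dense Zariski open subset of any irreducible subvariety $Z$ of $\MdR$ or $\MB$. We write $\rk Z$ for the generic rank of this form, an even number not exceeding $\dim Z$. We use the same notation for subvarieties of $\Rep$.

\begin{theorem}\label{T1}
Let $Z\subset\MdR$ be an irreducible closed algebraic subvariety, and let $V$ be its Zariski closure in $\MB$. Then
\begin{equation}\label{main}
\rk Z+\rk V\ge 2\dim Z .
\end{equation}
In particular, if $Z$ is Lagrangian, that is, $\rk Z=0$ and $2\dim Z=\dim M$, then $V=\MB$.
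\end{theorem}

For question (I) this gives the following.

\begin{theorem}\label{T2}
Every irreducible bi-algebraic subvariety $Z\subset M$ satisfies $\rk Z=\dim Z$, and so has even dimension. Moreover, $\Omega|_Z$ is nondegenerate at every smooth point of $Z$ that represents an irreducible connection.
\end{theorem}

For opers no algebraicity is needed. We map $\Op_G$ to $M$ by the adjoint representation, so that $n=\dim G$.

\begin{theorem}\label{T3}
Let $S$ be a connected, locally closed complex submanifold of $\Op_G$, and let $V$ be the Zariski closure of its image in $\MB$. Then $\rk V\ge2\dim S$.
\end{theorem}

\begin{corollary}\label{C1}
\begin{enumerate}
\item[(i)] The monodromies of $G$-opers on $X$ are Zariski dense in an irreducible component of $\Hom(\pi_1X,G)/\!\!/G$.
\item[(ii)] The opers with monodromy in a closed algebraic subvariety $V\subset\MB$ form an analytic set of dimension at most $\frac12\dim V$.
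\item[(iii)] If $\mathcal N$ is a compact oriented $3$-manifold with boundary $X$, the opers whose monodromy extends to $\pi_1\mathcal N$ form a closed discrete subset of $\Op_G$.
\end{enumerate}
\end{corollary}

Parts (i) and (iii) extend the theorems of \cite{DK} and \cite{Du} to all $G$. By (i), the bound in (ii) is attained.

We next collect the facts about $\lambda$-connections that we use. A $\lambda$-connection obeys the Leibniz rule with $d$ replaced by $\lambda d$. It is $\lambda$ times a connection if $\lambda\ne0$, and a Higgs field if $\lambda=0$. The following are due to Simpson \cite{S94,S97,S10}.
\begin{itemize}
\item[(H1)] Semistable $\lambda$-connections of rank $n$ and degree $0$, framed at a point, have a fine moduli scheme $\mathcal H$. It has a good quotient $\MH$ by $GL_n$, which is quasi-projective.
\item[(H2)] Scaling identifies $\{\lambda\ne0\}\subset\MH$ with $\MdR\times\C^*$. Every $\C^*$-orbit has a limit in the fibre $\MD=\{\lambda=0\}$.
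\item[(H3)] The characteristic polynomial defines a proper $\C^*$-equivariant map, the Hitchin map, from $\MD$ to $\bigoplus_{j=1}^nH^0(X,K_X^j)$.
\item[(H4)] For a family $\mathcal F$ on $X\times Y$ put $\kappa=-\int_X\ch_2(\mathcal F)\in H^2(Y,\mathbb R)$. For a family of semistable Higgs bundles, $\kappa$ is a positive multiple of the pull-back of an ample class on $\MD$.
\end{itemize}
To obtain (H4) in this form, let $p$ be the projection to $Y$ and $r_l$ the rank of $p_*\mathcal F(l)$. The polarization in the construction of $\MD$ pulls back to a power of $(\det p_*\mathcal F(l'))^{r_l}\otimes(\det p_*\mathcal F(l))^{-r_{l'}}$, where $l'\gg l\gg0$. By Grothendieck--Riemann--Roch, its class is a positive multiple of $\kappa$.

Finally, for a family of flat connections over a manifold $Y$,
\begin{equation}\label{AB}
[\Omega]=-4\pi^2\kappa\quad\text{in }H^2(Y,\C);
\end{equation}
cf.\ \cite{AB}. Indeed, extend the family to a connection on $X\times Y$. Its curvature $F$ vanishes along $X$, so $-\frac12\int_X\tr F\wedge F$ equals (\ref{Omega}).

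Section 2 derives the theorems from Lemmas \ref{L1} and \ref{L2}. Section 3 contains the asymptotic analysis and proves these lemmas. Section 4 lists what remains open. Four technical arguments are placed in Appendices A--D.

\section{Proof of the main results}

For a matrix $B$, let $|B|$ be its Hilbert--Schmidt norm and $\nu(B)$ the sum of the squared moduli of its eigenvalues. For a matrix $(1,0)$-form $\phi=B\,dz$, with $z=x_1+ix_2$, put
\[
\E(\phi)=\int_X\nu(B)\,dx_1dx_2 .
\]
This is a continuous function of the characteristic polynomial of $\phi$. It vanishes only if $\phi$ is nilpotent.

Let $\BB$ be the closed unit ball in $\C^N$. A {\it large family} consists of flat connections
\begin{equation}\label{large}
\nabla_R(w)=d+R\,\phi_R(w)+\eta_R(w)
\end{equation}
on $X\times\C^n$, indexed by a sequence $R\to+\infty$, and of representations $\rho_R(w)\in\Rep$ conjugate to their monodromies. We require the following.
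\begin{itemize}
\item All data are smooth on $X$ and holomorphic in $w$ near $\BB$.
\item $\phi_R$ has type $(1,0)$, and $\phi_R\to\phi$ uniformly on $X\times\BB$.
\item $\phi_R$ and $\eta_R$ are bounded in $C^2(X)$, uniformly in $R$ and $w\in\BB$.
\item $|\rho_R(w)(\gamma)|\le e^{C_\gamma R}$ for each $\gamma\in\pi_1X$ and all $w\in\BB$.
\end{itemize}
By Gronwall's inequality, the last condition is automatic for the monodromy in the given frame. We write $\E(w)=\E(\phi(w))$.

The first lemma turns the behavior of $\E$ into a lower bound for the rank.

\begin{lemma}\label{L1}
Every irreducible closed algebraic subvariety $\V\subset\Rep$ carries a vector $\mathbf s\not\equiv0$ of regular functions with the following property. Suppose we are given a large family, closed analytic sets $S_R$ of pure dimension $k\ge1$ in a neighborhood of $\BB$, and smooth points $w_R\in S_R$ tending to $0$. Assume that
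\begin{enumerate}
\item[(a)] $\rho_R(S_R)\subset\V$;
\item[(b)] $|\mathbf s(\rho_R(w_R))|\ge e^{-R}$;
\item[(c)] $\E(w)-\E(0)-\re P(w)\ge c$ on every $S_R\cap\partial\BB$, for a constant $c>0$ and a function $P$ holomorphic near $\BB$ with $P(0)=0$.
\end{enumerate}
Then $\rk\V\ge2k$.
\end{lemma}

The second lemma says that a variety on which $\Omega$ has small rank has many spectral curves at infinity.

\begin{lemma}\label{L2}
Let $Z\subset\MdR$ be an irreducible closed algebraic subvariety of dimension $m$. There is a smooth irreducible variety $\Y$, with a regular function $\lambda$ and an algebraic family of semistable $\lambda$-connections, such that, with $Y_0=\lambda^{-1}(0)$:
\begin{enumerate}
\item[(a)] division by $\lambda$ maps $\Y\setminus Y_0$ onto $Z$;
\item[(b)] the Hitchin image of $Y_0$ is nonempty, closed and $\C^*$-invariant;
\item[(c)] if this image has dimension $k$, then $\rk Z\ge2(m-k)$.
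\end{enumerate}
\end{lemma}

\textbf{Proof of Theorem \ref{T1}.}
By Lemma \ref{L2}, it suffices to show that $\rk V\ge2k$, and we may assume $k\ge1$. Choose a component $W$ of $Y_0$ whose Hitchin image $\mathcal B$ has dimension $k$. Then $\mathcal B$ is a component of the image of $Y_0$. It is therefore $\C^*$-invariant and contains $0$.

Choose a polynomial $\chi\not\equiv0$ on $\mathcal B$ such that every $b\in\mathcal B$ with $\chi(b)\neq0$ has two properties. First, $b$ is a smooth point of $\mathcal B$. Second, $b$ is the image of a point of $W$ at which the reduced variety $Y_0$ is smooth and $W\to\mathcal B$ is a submersion.

Since $\E$ vanishes at $0$ and is positive on the unit sphere, for small $\delta>0$ the function $\E(b)-\delta|b|^2-\delta\log|\chi(b)|$ attains its minimum on $\mathcal B\cap\{|b|\le1\}$ at a point $b_0$ with $|b_0|<1$ and $\chi(b_0)\neq0$. Near $b_0$ we then have
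\begin{equation}\label{peak}
\E(b)-\E(b_0)-\re P(b)\ge\delta|b-b_0|^2,
\end{equation}
with $P$ holomorphic and $P(b_0)=0$.

Take a point of $W$ over $b_0$ as above. Choose coordinates $(t,w)$ on $\Y$ centered there, with $w=(w',w'')$ and $w'\in\C^k$, such that $\lambda=t^l$ and the Hitchin map on $\{t=0\}$ is $w\mapsto w'$ in a chart of $\mathcal B$.

Near this point the family of bundles has a smooth trivialization that is holomorphic in $(t,w)$. To get one, patch local holomorphic identifications with the central bundle by a partition of unity on $X$. In this trivialization the flat connections are
\[
d+t^{-l}\varphi(t,w)+\eta(t,w),
\]
where $\varphi$ has type $(1,0)$, $\varphi(0,w)$ is the Higgs field, and $\varphi,\eta$ are holomorphic in $(t,w)$. After rescaling $w$, we may assume that they are defined for $w$ near $\BB$.

Let $\rho(t,w)$ be the monodromy for $t\neq0$, and let $\V\subset\Rep$ be the Zariski closure of its values. This variety is irreducible. Its image in $\MB$ lies in $V$ and contains an open piece of $Z$. Hence the image is dense in $V$, and $\rk\V=\rk V$.

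Let $\mathbf s$ be given by Lemma \ref{L1}. Choose $w_j\to0$ such that $\mathbf s(\rho(\cdot,w_j))\not\equiv0$. By Cauchy's estimate for a nonzero Laurent coefficient, the maximum of this function on $|t|=\tau$ is at least a constant times a power of $\tau$. So there are $t_j\to0$ with
\[
|\mathbf s(\rho(t_j,w_j))|\ge e^{-R_j},\qquad R_j=|t_j|^{-l}.
\]
Along a subsequence on which $t_j/|t_j|$ converges, we have a large family. Take $S_{R_j}=\{w''=w_j''\}$. On $S_{R_j}\cap\partial\BB$ we have $|w'|\ge\frac12$ for large $j$, so (\ref{peak}) gives condition (c). Lemma \ref{L1} yields $\rk V\ge2k$, which proves (\ref{main}).

If $Z$ is Lagrangian, (\ref{main}) gives $\dim V\ge\dim\MB$, so $V=\MB$. \qed
\medskip

\textbf{Proof of Theorem \ref{T2}.}
Here $V=Z$, and (\ref{main}) gives $\rk Z=\dim Z=:2k$. On the locus of irreducible connections, $\Omega$ is algebraic for both structures, since it is the cup product in Betti or in algebraic de Rham cohomology. On the smooth part of $Z$ in this locus, the zero set of $\Omega^k$ is empty or has pure codimension one. In the second case the components of its closure would be bi-algebraic of odd dimension, which we have just excluded. \qed
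\medskip

\textbf{Proof of Theorem \ref{T3}.}
Replace $S$ by an irreducible component of the preimage of $V$ that contains it. This does not change $V$ or decrease $k=\dim S$, and $S$ is now a closed analytic set. We may assume $k\ge1$.

Let $e,\mathsf h,f$ be a principal triple in the Lie algebra of $G$, normalized by $[\mathsf h,e]=e$, $[\mathsf h,f]=-f$ and $[e,f]=2\mathsf h$. Let $e_j$ be a basis of the centralizer of $e$ with $[\mathsf h,e_j]=d_je_j$. In a uniformizing coordinate the opers are \cite{BD}
\[
d+\Big(f+\sum_jq_je_j\Big)dz,\qquad q\in\bigoplus_jH^0(X,K_X^{d_j+1})=\C^N .
\]
Let $\rho(q)$ be the monodromy in this frame.

Let $r|dz|$ be the hyperbolic metric. Apply the scaling $q_j=R^{d_j+1}w_j$ and the Liouville--Green gauge transformation $\exp(e\,\partial_z\log r)(Rr)^{\mathsf h}$. The connection form becomes (cf.\ \cite{DFKMMN})
\[
Rr\Big(f+\sum_jr^{-d_j-1}w_je_j\Big)dz+\mathsf h\,(\bar\partial-\partial)\log r+\frac{\partial_z\partial_{\bar z}\log r}{Rr}\,e\,d\bar z .
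\]
The transition functions are now $(\gamma'/|\gamma'|)^{\mathsf h}$, where $\gamma$ is a deck transformation. They define a Hermitian bundle of degree zero that does not depend on $R$ or $w$. In a global unitary frame of this bundle we obtain the form (\ref{large}).

The gauge transformation and its inverse grow polynomially in $R$. Hence $\rho_R(w)=\rho(q)$ satisfies the required bound, and we have a large family. By Kostant \cite{Ko}, $f+\sum c_je_j$ is nilpotent only when all $c_j$ vanish. Thus $\E(0)=0$ and $\E\ge c>0$ on $\partial\BB$.

Let $\V$ be the Zariski closure of $\rho(S)$, and fix a smooth point $q^0\in S$ with $\mathbf s(\rho(q^0))\neq0$. Let $S_R$ and $w_R$ be the images of $S$ and $q^0$ under the scaling. Lemma \ref{L1} applies with $P=0$, and gives $\rk V=\rk\V\ge2k$. \qed
\medskip

\textbf{Proof of Corollary \ref{C1}.}
Part (ii) is immediate from Theorem \ref{T3}.

For (i), take $S=\Op_G$. The Zariski closure in the $G$-character variety is irreducible and has dimension at least $(2g-2)\dim G$. It contains the monodromy of $q=0$. This representation has finite centralizer, so it lies on a unique component, of dimension $(2g-2)\dim G$ \cite{Go}.

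For (iii), the classes of representations that extend to $\pi_1\mathcal N$ form a constructible subset of $\MB$. Its preimage in $\Op_G$ is a finite union of differences of closed analytic sets. If this preimage had an accumulation point, it would contain a holomorphic disc $S$. The Zariski closure $V$ of the image of $S$ would then be dominated by a subvariety of $\Hom(\pi_1\mathcal N,GL_n)$. There $\Omega$ vanishes by Stokes' theorem. So $\rk V=0$, contrary to Theorem \ref{T3}. \qed

\section{Uniform asymptotics and the proofs of Lemmas \ref{L1} and \ref{L2}}

We construct a real $2$-form $\beta$ cohomologous to $\Omega$ and describe it in two ways. Near the boundary of an algebraic variety of representations, it is close to a constant form in angular variables. On a large family, it has a potential close to $\frac14R^2\E$. A minimum principle compares the two descriptions. This is in the spirit of the comparison between a K\"ahler form and a piecewise linear symplectic form in \cite{Du}. Below, $J$ denotes the complex structure on tangent vectors.

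\subsection{The form $\beta$}

Consider a holomorphic family of flat connections $\nabla$ over a manifold $Y$, with a smooth family of Hermitian metrics $h$. Write $\nabla=D+\psi$, with $D$ unitary and $\psi$ Hermitian. Extend $D$ to $X\times Y$ by the Chern connection in the $Y$-directions, and let $F$ be the curvature. Put
\[
\beta_h=-\frac12\int_X\tr F\wedge F .
\]
This is a closed real $2$-form on $Y$, and $[\beta_h]=[\Omega]$ by (\ref{AB}).

We now choose a metric that depends only on the monodromy. Fix a smooth triangulation of $X$ and a smooth partition of unity $(\chi_a)$ subordinate to the open stars of the vertices $a$. Continuation along fixed paths trivializes the flat bundle of $\rho$ over each star. In a flat frame over a triangle, these trivializations are given by matrices $g_a=\rho(\gamma_a)$, for certain fixed $\gamma_a\in\pi_1X$. For an integer $l\ge1$, embed the flat bundle in a trivial one by
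\begin{equation}\label{embed}
y\mapsto(\chi_a^{\,l}g_ay)_a ,
\end{equation}
and let $H_l$ be the induced metric.

Let $\Pi$ be the orthogonal projection onto the image, and let $\Lambda$ be the block diagonal matrix with blocks $l\log\chi_a$. Flat sections satisfy $dy=d\Lambda\,y$ in the trivial bundle. Hence
\begin{equation}\label{psiH}
D=\Pi\circ d,\qquad \psi=-\Pi\,d\Lambda\,\Pi .
\end{equation}
Since (\ref{embed}) is holomorphic in $\rho$, the extended connection is also $\Pi\circ d$. It is thus pulled back from the tautological bundle of a Grassmannian.

For a triangle $T=(a,b,c)$, split the Pl\"ucker vector of the $3n\times n$ matrix $(g_a;g_b;g_c)$ into its components
\[
p_I(\rho)\in{\textstyle\bigwedge^{i}\C^n\otimes\bigwedge^{j}\C^n\otimes\bigwedge^{n-i-j}\C^n},\qquad I=(i,j).
\]
Each $p_I$ is the image of a fixed nonzero vector under exterior powers of $g_a,g_b,g_c$. So the functions $u_{T,I}=\log|p_I|$ are smooth and plurisubharmonic, and $|u_{T,I}|\le C_0R$ on a large family.

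Over $T$, the map to the Grassmannian factors through the map $(\chi_a^l:\chi_b^l:\chi_c^l)$ to the standard simplex. That map preserves faces, so it has degree one. Parametrize the open simplex by $x\in\mathbb R^2$, and let $\mathbf c$ be the unitarily invariant form $-\frac12\tr F\wedge F$ on the Grassmannian. We obtain
\begin{equation}\label{beta}
\beta:=\beta_{H_l}=\sum_T\int_{\mathbb R^2}\G_T^*\mathbf c,\qquad
\G_T(x,\rho)=\Big[\sum_Ie^{\langle I,x\rangle}p_I(\rho)\Big],
\end{equation}
which does not depend on $l$. Integration of characteristic forms over such torus orbits goes back to Gelfand and MacPherson \cite{GM}.

\begin{lemma}\label{L3}
Let $\V\subset\Rep$ be an irreducible closed algebraic subvariety. Some smooth dense Zariski open set $U\subset\V$ has a smooth projective compactification $\overline U$, with normal crossing boundary, for which the following holds. Let $|v|$ be any Hermitian metric on $\overline U$, and put
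\[
\|v\|^2=|v|^2+\sum_{T,I}|\partial u_{T,I}(v)|^2 .
\]
Let $z_i$ be coordinates centered at $\xi\in\overline U$ in which $U=\{z_1\cdots z_r\neq0\}$, and let $\theta_i=\arg z_i$. Then there is a form $\alpha=\sum_{i<j\le r}\alpha_{ij}\,d\theta_i\wedge d\theta_j$, with constant real coefficients and rank at most $\rk\V$, such that for every $\delta>0$
\begin{equation}\label{trop}
|(\beta-\alpha)(v,v')|\le\delta\big(\|v\|^2+\|v'\|^2\big)+C_\delta\big(|v|^2+|v'|^2\big)
\end{equation}
on the part of $U$ in some neighborhood of $\xi$.
\end{lemma}

The proof is in Appendix A.

\subsection{A potential for $\beta$ and its asymptotics}

Restrict a family to a holomorphic disc with coordinate $x_3+ix_4$. Put $\Delta=\partial_3^2+\partial_4^2$ and $b_h=\beta_h(\partial_3,\partial_4)$. Let $x_1+ix_2$ be a coordinate on $X$, and let $\mu\in\{1,2\}$. In a unitary frame, the operators $D_1+\psi_1$, $D_2+\psi_2$ and $D_3+iD_4$ commute. Taking Hermitian and anti-Hermitian parts gives
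\begin{equation}\label{curv}
F_{12}=-[\psi_1,\psi_2],\qquad F_{\mu3}=iD_4\psi_\mu,\qquad F_{\mu4}=-iD_3\psi_\mu .
\end{equation}
Suppose that $\nabla=d+A_zdz+A_{\bar z}d\bar z$ depends holomorphically on the parameter, and let $h_0$ be the standard metric. Then $F_{34}=0$, and (\ref{curv}) gives
\begin{equation}\label{b0}
b_{h_0}=\frac14\,\Delta\int_X\big(|A_z|^2-|A_{\bar z}|^2\big)\,dx_1dx_2 .
\end{equation}

Next let $h,h'$ be two metrics, with $h'=e^{-2\sigma}$ in an $h$-unitary frame. Join them by $e^{-2\tau\sigma}$, $0\le\tau\le1$. In unitary frames this replaces each of the three operators $\mathcal D$ by $e^{-\tau\sigma}\mathcal De^{\tau\sigma}$. Writing a dot for $\partial_\tau$, we get
\begin{equation}\label{var}
\dot\psi_\mu=D_\mu\sigma,\qquad\dot D_\mu=[\psi_\mu,\sigma],\qquad\dot D_3=iD_4\sigma,\qquad\dot D_4=-iD_3\sigma .
\end{equation}
The Chern--Weil formula gives $\dot b=\partial_4\Gamma_3-\partial_3\Gamma_4$, where
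\[
\Gamma_j=\int_X\tr\big(\dot D_1F_{2j}-\dot D_2F_{1j}+\dot D_jF_{12}\big)\,dx_1dx_2 .
\]
By (\ref{curv}) and (\ref{var}), $\Gamma_3=\partial_4\Theta$ and $\Gamma_4=-\partial_3\Theta$, for the real function
\[
\Theta=-i\int_X\tr\big(\sigma[\psi_1,\psi_2]\big)\,dx_1dx_2 .
\]
Therefore
\begin{equation}\label{trans}
b_{h'}-b_h=\Delta\Vol(h,h'),\qquad \Vol(h,h'):=\int_0^1\Theta\,d\tau .
\end{equation}
This is a transgression of the kind used by Donaldson \cite{Do}.

The {\it tension} of a metric is the matrix density $\T(h)=(D_1\psi_1+D_2\psi_2)\,dx_1dx_2$. It controls $\Vol$, however far apart the two metrics are.

\begin{lemma}\label{L4}
For any two metrics on a flat bundle of rank $n$ over $X$,
\[
|\Vol(h,h')|\le C_n\int_X\big(|\T(h)|+|\T(h')|\big).
\]
\end{lemma}

Diagonalization of the leading term of (\ref{large}) breaks down at turning points. We use instead an approximate diagonalization that stays smooth there.

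\begin{lemma}\label{L5}
Given $K>0$ and $0<\varepsilon<1$, there is a smooth map $\Sigma$ from $n\times n$ matrices to Hermitian matrices, with $\Sigma(e^{i\theta}B)=\Sigma(B)$, such that $B'=e^{-\Sigma(B)}Be^{\Sigma(B)}$ satisfies, for $|B|\le K$,
\[
\nu(B)\le|B'|^2\le\nu(B)+\varepsilon^2,\qquad\big|[B',B'^*]\big|\le(4K+2)\varepsilon .
\]
\end{lemma}

These two lemmas are proved in Appendices B and C. They lead to the main asymptotic formula.

\begin{lemma}\label{L6}
For a large family and $0<\varepsilon<1$, there are smooth real functions $\Psi_R$ near $\BB$ with the following properties. On every holomorphic disc, $\Delta\Psi_R=(\rho_R^*\beta)(\partial_3,\partial_4)$. For all large $R$,
\begin{equation}\label{asym}
\Big|\Psi_R(w)-\frac{R^2}{4}\E(w)\Big|\le C\varepsilon R^2,\qquad w\in\BB,
\end{equation}
where $C$ does not depend on $\varepsilon$.
\end{lemma}

\textbf{Proof.}
Write $\phi_R=B\,dz$, and fix a conformal metric $r|dz|$ on $X$. The Hermitian matrix $\sigma=\Sigma(B/r)$ does not depend on the coordinate. Put $h_1=e^{-2\sigma}$, and let $H=H_l$ with $l=\lceil R\rceil$. Define
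\[
\Psi_R=\frac14\int_X\big(|A_z|^2-|A_{\bar z}|^2\big)\,dx_1dx_2+\Vol(h_0,h_1)+\Vol(h_1,H).
\]
The first claim follows from (\ref{beta}), (\ref{b0}) and (\ref{trans}). We estimate the three terms.

The first term is $\frac14R^2\int|B|^2+O(R)$.

Along the path from $h_0$ to $h_1$, the connection form in the unitary frame is $RB_\tau dz+O_\varepsilon(1)$. Here $B_\tau=e^{-\tau\sigma}Be^{\tau\sigma}$, and both $B_\tau$ and the remainder are bounded in $C^1(X)$. Thus, up to $O_\varepsilon(1)$,
\[
\psi_1=\tfrac R2(B_\tau+B_\tau^*),\qquad\psi_2=\tfrac{iR}2(B_\tau-B_\tau^*).
\]
It follows that
\[
\Theta=-\frac{R^2}2\int_X\tr\big(\sigma[B_\tau,B_\tau^*]\big)+O_\varepsilon(R)=\frac{R^2}4\,\partial_\tau\int_X|B_\tau|^2+O_\varepsilon(R).
\]
By Lemma \ref{L5}, the first two terms of $\Psi_R$ add up to
\[
\tfrac14R^2\big(\E(\phi_R(w))+O(\varepsilon^2)\big)+O_\varepsilon(R).
\]

It remains to bound the two tensions. The same expansion gives $\T(h_1)=\big(R^2[B_1,B_1^*]+O_\varepsilon(R)\big)dx_1dx_2$, so
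\begin{equation}\label{ten1}
\int_X|\T(h_1)|\le C\varepsilon R^2+O_\varepsilon(R).
\end{equation}
For $H$, put $Q_\mu=(1-\Pi)\,\partial_\mu\Lambda\,\Pi$, so that $\partial_\mu\Pi=Q_\mu+Q_\mu^*$. Then (\ref{psiH}) gives
\[
\T(H)=\Big(\mathcal K-2\sum_\mu Q_\mu^*Q_\mu\Big)dx_1dx_2,\qquad
\mathcal K=-l\sum_a\Pi_a\,(\partial_1^2+\partial_2^2)\log\chi_a ,
\]
where $\Pi_a$ is the compression by $\Pi$ of the projection onto the $a$-th block.

At each point some $\chi_b$ is at least $\frac13$, and $|g_ag_b^{-1}|\le e^{CR}$. Hence, in operator norm,
\[
\|\Pi_a\|\le\min\{1,(C\chi_a)^{2l}\}\le(C\chi_a)^2 .
\]
For $l\geq2$ the formulas therefore extend continuously across the zeros of $\chi_a$. The second derivatives of $\log\chi_a$ are $O(\chi_a^{-2})$, so $\mathcal K=O(R)$.

By the divergence theorem, $\int_X\tr\T(H)=0$. So the trace of the nonnegative matrix $2\sum Q_\mu^*Q_\mu$ has integral $O(R)$, and
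\begin{equation}\label{ten2}
\int_X|\T(H)|=O(R).
\end{equation}
Lemma \ref{L4}, with (\ref{ten1}) and (\ref{ten2}), bounds the third term of $\Psi_R$ by $C\varepsilon R^2+O_\varepsilon(R)$. Since $\E(\phi_R(w))\to\E(w)$ uniformly, (\ref{asym}) follows. \qed

\subsection{Proof of Lemma \ref{L1}}

Take $\overline U$ from Lemma \ref{L3} and embed it in a projective space. Write the embedding as $[\mathbf s]$, where $\mathbf s$ is a vector of regular functions on $\V$. After multiplying by a common factor, we may assume that $\mathbf s$ vanishes on $\V\setminus U$. Normalize the Fubini--Study metric so that $\Delta\log|\mathbf s|=|\partial_3|^2$ on holomorphic discs where $\mathbf s\neq0$.

Let $\delta>0$. By compactness, finitely many of the neighborhoods in Lemma \ref{L3} cover $\overline U$, so one constant $C_\delta$ serves for all of them. Put $C'=2(\delta+C_\delta)$.

Let $\chi_R$ be holomorphic near $\BB$, zero on the singular set of $S_R$, and equal to $1$ at $w_R$. Choose $\delta_R>0$ so small that $\delta_R\log|\chi_R|\le1$ on $\BB$. Regarding $u_{T,I}$ and $\mathbf s$ as functions of $w$ through $\rho_R$, define on $S_R\cap\BB$
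\begin{align*}
\Phi={}&\Psi_R-\frac{R^2}4\re P-\delta R^2|w|^2-\delta\sum_{T,I}(u_{T,I}+C_0R)^2\\
&-C'\log|\mathbf s|-\delta_R\log|\chi_R| .
\end{align*}
This function is continuous with values in $(-\infty,+\infty]$. By (\ref{asym}) and hypothesis (b),
\[
R^{-2}\Phi(w_R)\le\tfrac14\E(0)+C\varepsilon+o(1).
\]
By (\ref{asym}), hypothesis (c) and the bound $\log|\mathbf s|\le CR$,
\[
R^{-2}\Phi\ge\tfrac14\E(0)+\tfrac c4-C\varepsilon-C\delta-o(1)\quad\text{on }S_R\cap\partial\BB .
\]
The constants $C$ do not depend on $\varepsilon$ or $\delta$. Fix $\varepsilon$ and $\delta$ small, and then $R$ large. The minimum of $\Phi$ is then attained at an interior point $w_*$. Since $\Phi(w_*)$ is finite, $w_*$ is a smooth point of $S_R$ and $\rho_R(w_*)\in U$.

Let $\dot w\neq0$ be tangent to $S_R$ at $w_*$, and put $v=d\rho_R(\dot w)$. On a holomorphic disc in $S_R$ with this tangent, $\Delta\Phi\ge0$ at $w_*$. Each $u_{T,I}+C_0R$ is nonnegative and subharmonic on the disc, so the Laplacian of its square is at least $8|\partial u_{T,I}(v)|^2$. Also $\Delta|w|^2>0$. Hence
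\[
\beta(v,Jv)>8\delta\sum_{T,I}|\partial u_{T,I}(v)|^2+C'|v|^2\ge2\delta\|v\|^2+2C_\delta|v|^2 .
\]
Let $\alpha$ belong to a neighborhood containing $\rho_R(w_*)$. By (\ref{trop}), $\alpha(v,Jv)>0$. Thus $\rho_R^*\alpha$ is nondegenerate on the real $2k$-dimensional space $T_{w_*}S_R$. So $\alpha$ has rank at least $2k$, and Lemma \ref{L3} gives $\rk\V\ge2k$. \qed

\subsection{Proof of Lemma \ref{L2}}

Let $\mathcal Z$ be the closure of $Z\times\C^*$ in $\MH$, and let $Z_0=\mathcal Z\cap\MD$. By (H2), $Z_0$ is nonempty and $\C^*$-invariant. Being the zero set of $\lambda$, it has pure dimension $m$.

By Appendix D, there is a smooth irreducible variety $\Y$ carrying a family whose classifying map $\Y\to\mathcal Z$ is proper, surjective and generically finite. Parts (a) and (b) follow from (H2) and (H3).

For (c), compose the Hitchin map with a finite map from its image onto $\C^k$. This gives a proper map $\varpi:Y_0\to\C^k$, which we extend smoothly to $\Y$. Let $O$ be a relatively compact open neighborhood in $\Y$ of $Y_0\cap\{|\varpi|\le1\}$. For some $\epsilon>0$ we have $|\varpi|>1$ on $\partial O\cap\{|\lambda|\le\epsilon\}$.

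Let $\omega\ne0$ be a nonnegative form of top degree on $\C^k$, with compact support in the open unit ball. Extend $\varpi^*\omega|_O$ by zero. The result is a smooth closed form $\widetilde\omega$ on $\{|\lambda|<\epsilon\}$, whose support is proper over the disc. Represent $\kappa$ by a closed form. By Stokes' theorem,
\[
\mathcal I=\int_{Y_\lambda}\widetilde\omega\wedge\kappa^{m-k}
\]
does not depend on $\lambda$, where the fibres $Y_\lambda$ are counted with multiplicities.

We compute $\mathcal I$ at $\lambda=0$ by integrating first over the compact fibres of $\varpi$. By (H4), every component of $Y_0$ contributes a nonnegative number. Some component maps onto a component of $Z_0$ with $k$-dimensional Hitchin image. This map is generically finite, since both varieties have dimension $m$. Its general $\varpi$-fibre therefore has an $(m-k)$-dimensional image in $\MD$, and its contribution is positive. Hence $\mathcal I>0$.

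For all but finitely many $\lambda\neq0$, the fibre $Y_\lambda$ is smooth and each of its components dominates $Z$. For small such $\lambda$, the class $\kappa^{m-k}$ is nonzero on $Y_\lambda$, because $\mathcal I\ne0$. By (\ref{AB}), $\Omega^{m-k}$ does not vanish identically there. So $\rk Z\ge2(m-k)$. \qed

\section{Discussion}

We have used connections with large data to bound from below the rank of the Goldman form on a Zariski closure. Several problems remain.

First, Theorem \ref{T2} is only a necessary condition. In rank one, bi-algebraic subvarieties are hyperk\"ahler. We do not prove this in higher rank. Nor do we prove that the variety $V$ in Theorem \ref{T1} is itself bi-algebraic.

Second, let $S\subset M$ be any irreducible analytic germ, with Zariski closures $Z$ in $\MdR$ and $V$ in $\MB$. One may ask whether $\rk Z+\rk V\ge2\dim S$. This would be an inequality of Ax--Schanuel type. Theorem \ref{T1} proves it when $S$ is open in $Z$, and Theorem \ref{T3} proves it when $S$ consists of opers.

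Finally, we have not allowed poles. With regular or irregular singularities, formula (\ref{trans}) acquires boundary terms. Controlling them would bring in the Stokes data of the Painlev\'e equations, the setting of \cite{LLLZ}.

\appendix

\section*{Appendix A: Proof of Lemma \ref{L3}}

For a triangle $T$, call a set $\mathbf t$ of three affinely independent indices a {\it triple}. Given a triple, each index $I$ is an affine combination $I=\sum_{K\in\mathbf t}c_KK$ with rational coefficients. Clearing denominators gives an integer relation $\sum e_KK=0$.

By resolution of singularities, choose $U$ and $\overline U$ so that finitely many rational maps extend to $\overline U$. These are the maps $[p_I]$ and, for each relation above, the map
\[
\Big[\bigotimes_{e_K>0}p_K^{\otimes e_K}:\bigotimes_{e_K<0}p_K^{\otimes(-e_K)}\Big]
\]
to the projective space of the direct sum. We do this for all $T$.

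Near $\xi$, the first condition gives $p_I=z^{m_I}\hat p_I$, where $m_I\in\mathbb Z^r$ and $\hat p_I$ is holomorphic and nowhere zero. Put
\[
n_I^{\mathbf t}=m_I-\sum_{K\in\mathbf t}c_Km_K .
\]
By the second condition, the entries of each vector $n_I^{\mathbf t}$ are all $\ge0$ or all $\le0$. Let $\zeta=(\log z_1,\dots,\log z_r)$. Then $|\langle m_I,d\zeta(v)\rangle|\le C\|v\|$. Hence the derivative of $\G=\G_T$ along $v$ is $O(\|v\|)$, uniformly in $x$.

\medskip
{\it Localization.} Let $\omega_I\ge0$ be proportional to $e^{\langle I,x\rangle}|p_I|$, with $\sum\omega_I^2=1$. The $p_I$ are mutually orthogonal. So the Gram matrix of $\partial_{x_1}\G$ and $\partial_{x_2}\G$ is the covariance matrix of $I$ for the weights $\omega_I^2$. By the Cauchy--Binet formula, the integrand of (\ref{beta}) on $(v,v')$ is at most
\[
C\,\|v\|\,\|v'\|\sum_{\mathbf t}\prod_{K\in\mathbf t}\omega_K .
\]

For a triple $\mathbf t$, let $L=L_{\mathbf t}$ be the real $2\times r$ matrix for which $\langle K,L\zeta\rangle+\langle m_K,\zeta\rangle$ is the same for all $K\in\mathbf t$. Then $L\,d\zeta(v)=O(\|v\|)$, and
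\[
\G(x,z)=\widetilde\G(x-L\zeta,z),\qquad
\widetilde\G(y,z)=\Big[\sum_Ie^{\langle I,y\rangle+\langle n_I^{\mathbf t},\zeta\rangle}\hat p_I(z)\Big],\quad y\in\C^2 .
\]
Since $n_K^{\mathbf t}=0$ for $K\in\mathbf t$, affine independence gives
\[
\prod_{K\in\mathbf t}\omega_K\le Ce^{-c|x-L\re\zeta|}.
\]
Call $\mathbf t$ {\it good} if $n_I^{\mathbf t}\ge0$ for all $I$. If $\mathbf t$ is not good, some $\langle n_I^{\mathbf t},\re\zeta\rangle$ tends to $+\infty$ as $z\to\xi$. The integral of $\prod_{K\in\mathbf t}\omega_K$ then tends to zero, by dominated convergence.

So, for a large fixed radius and $z$ near $\xi$, the integral outside the discs of that radius about the good points $L_{\mathbf t}\re\zeta$ is an arbitrarily small multiple of $\|v\|\|v'\|$.

Discs with different matrices $L$ are disjoint for $z$ near $\xi$. To see this, let $\mathbf t,\mathbf t'$ be good with $L_{\mathbf t}\neq L_{\mathbf t'}$. The affine function $I\mapsto n_I^{\mathbf t}-n_I^{\mathbf t'}$ is nonconstant, $\ge0$ on $\mathbf t'$ and $\le0$ on $\mathbf t$. It is nonzero at some $I\in\mathbf t'$. For this $I$ and any $K\in\mathbf t$, we get $\langle I-K,(L_{\mathbf t}-L_{\mathbf t'})\re\zeta\rangle\to-\infty$.

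\medskip
{\it The contribution of one disc.} Let $\mathbf t$ be good, and keep $\theta=\im\zeta$ bounded. As $z\to\xi$, the map $\widetilde\G(\cdot,z)$ converges in $C^1$ on compact sets to
\[
\G_0(y)=\Big[\sum_{n_I^{\mathbf t}=0}e^{\langle I,y\rangle}\hat p_I(\xi)\Big].
\]
On such sets, the $z$-derivative of $\widetilde\G$ along $v$ is $o(1)\|v\|+O(|v|)$. On the disc we may therefore replace $\G$ by $\G_0(x-L\zeta)$, with an error
\[
o(1)\|v\|\|v'\|+O\big(|v|\,\|v'\|+\|v\|\,|v'|\big).
\]
Imaginary translations of $y$ act on the Grassmannian by unitary maps. Hence
\[
\G_0^*\mathbf c=\varrho(\re y)\,d\re y_1\wedge d\re y_2\wedge d\im y_1\wedge d\im y_2 ,
\]
where $\varrho$ decays exponentially, by the bound above. For $y=x-L\zeta$ we have $\im y=-L\theta$. So the integral of the model over $x\in\mathbb R^2$ is $\big(\int\varrho\big)\,d(L\theta)_1\wedge d(L\theta)_2$.

Let $\alpha$ be the sum of these forms over all $T$ and all distinct good $L$. Fix the radius large and then take $z$ near $\xi$. Young's inequality gives (\ref{trop}).

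\medskip
{\it The rank of $\alpha$.} Consider the torus $|z_1|=\dots=|z_r|=\epsilon$, with the other coordinates zero. The vectors $v=\partial/\partial\theta_i$ have bounded $\|v\|$, and $|v|\to0$ as $\epsilon\to0$. By (\ref{trop}), the restriction of $\beta$ to the torus tends to $\alpha$. Its cohomology class does not depend on $\epsilon$, so $[\Omega]=[\beta]=[\alpha]$ on the torus. If $\alpha$ has rank $2k$, then $[\alpha]^k\ne0$. Hence $\Omega^k\not\equiv0$ on $U$, and $\rk\V\ge2k$. \qed

\section*{Appendix B: Proof of Lemma \ref{L4}}

Let $\sigma_i$ be the eigenvalues of $\sigma$. At each point use an orthonormal eigenbasis, and put $|\psi_{ij}|^2=\sum_\mu|(\psi_\mu)_{ij}|^2$. Then
\[
\big|\tr(\sigma[\psi_1,\psi_2])\big|\le\frac12\sum_{i,j}|\sigma_i-\sigma_j|\,|\psi_{ij}|^2 .
\]
It suffices to bound the integral of the right side over $X\times[0,1]$.

For $\delta>0$, the function
\[
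\sigma\mapsto\tr\sqrt{\delta^2+(\operatorname{ad}\sigma)^2}=\sum_{i,j}\sqrt{\delta^2+(\sigma_i-\sigma_j)^2}
\]
is smooth, convex and unitarily invariant. Its gradient $\Xi$ is diagonal in the same basis. The entries are $\Xi_i=2\sum_j\varsigma(\sigma_i-\sigma_j)$, where $\varsigma(x)=x/\sqrt{\delta^2+x^2}$. Thus $|\Xi|\le2n^{3/2}$. Since $\varsigma$ is odd and increasing,
\[
\Xi_i-\Xi_j\ge4\varsigma(\sigma_i-\sigma_j)\quad\text{when }\sigma_i\ge\sigma_j .
\]

By (\ref{var}),
\[
\dot\T=\sum_\mu\big(D_\mu D_\mu\sigma+[[\psi_\mu,\sigma],\psi_\mu]\big)\,dx_1dx_2 .
\]
Pair this with $\Xi$, which does not depend on $\tau$, and integrate by parts:
\begin{multline*}
\int_X\tr\big(\Xi\,(\T(h)-\T(h'))\big)\\
=\int_0^1\!\!\int_X\Big(\sum_\mu\tr(D_\mu\Xi\,D_\mu\sigma)+\sum_{i,j}(\Xi_i-\Xi_j)(\sigma_i-\sigma_j)|\psi_{ij}|^2\Big)dx_1dx_2\,d\tau .
\end{multline*}
Each term of the first sum is the Hessian of a convex function evaluated on $D_\mu\sigma$, so it is nonnegative. Letting $\delta\to0$, we obtain
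\[
4\int_0^1\!\!\int_X\sum_{i,j}|\sigma_i-\sigma_j|\,|\psi_{ij}|^2\,dx_1dx_2\,d\tau\le2n^{3/2}\int_X\big(|\T(h)|+|\T(h')|\big).
\]
This proves the lemma. \qed

\section*{Appendix C: Proof of Lemma \ref{L5}}

We use a regularized form of the minimization of Kempf and Ness \cite{KN}. For $\delta>0$ and positive definite $h$, consider
\[
\tr(hBh^{-1}B^*)+\delta\tr(h+h^{-1}).
\]
This function of $h$ is proper. Along a nonconstant geodesic $h=a^*e^{\tau\sigma}a$, it is a sum of exponentials in $\tau$ with nonnegative coefficients, and the last term makes its second derivative positive. So it has a unique minimum $h(B)$, which is nondegenerate. By the implicit function theorem, $h(B)$ is smooth in $B$. Put $\Sigma(B)=-\frac12\log h(B)$. This is invariant under $B\mapsto e^{i\theta}B$, and the first term at the minimum equals $|B'|^2$.

Take an orthonormal basis in which $B$ is upper triangular, and test with $h=\operatorname{diag}(y^{-2},\dots,y^{-2n})$, where $0<y<1$. This gives
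\[
|B'|^2\le\nu(B)+y^2K^2+2n\delta y^{-2n}.
\]
Choose $y$ and then $\delta$ so that the last two terms add up to at most $\varepsilon^2$.

By Schur's theorem, $B'$ is the sum of a normal matrix of norm $\nu(B)^{1/2}\le K$ and a matrix of squared norm $|B'|^2-\nu(B)\le\varepsilon^2$. Both assertions follow. \qed

\section*{Appendix D: Construction of the family $\Y$}

We rigidify by lines in the framed fibre, as in the theory of parabolic bundles. Let $PGL_n$ act on $\mathcal H\times(\mathbb P^{n-1})^{n+1}$, linearized by $\mathcal O(n,\dots,n)$. By (H1), the map $\mathcal H\to\MH$ is affine, so the relative geometric invariant theory quotient $\widetilde M\to\MH$ exists and is projective. It is surjective, because $n+1$ lines in general position are semistable by themselves.

Consider a semistable point whose orbit is closed in the semistable locus. Its stabilizer in $GL_n$ is reductive. This stabilizer is the group of units of the algebra of endomorphisms of the $\lambda$-connection that preserve the lines. That algebra is therefore semisimple.

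If the algebra were larger than $\C$, it would contain an idempotent of rank $d$ with $0<d<n$. Its image would contain some number $b$ of the lines, and its kernel the others. Semistability forces the corresponding one-parameter subgroup to act with weight zero on the linearization. This means $bn=d(n+1)$, which is impossible.

So closed orbits have trivial stabilizer in $PGL_n$. Hence all semistable orbits are closed and free, and the semistable locus is a principal $PGL_n$-bundle over $\widetilde M$. Twist the universal family by the inverse of the first line. Scalars act trivially on the twisted family, so it descends to $\widetilde M$.

Finally, take the closure in $\widetilde M$ of a closed point of the fibre over the generic point of $\mathcal Z$. Let $\Y$ be a resolution of this closure, with the pulled-back family. The map $\Y\to\mathcal Z$ is proper, surjective and generically finite. \qed

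\begin{thebibliography}{99}

\bibitem{AB} Atiyah and Bott, The Yang--Mills equations over Riemann surfaces, {\it Philos. Trans. Roy. Soc. London Ser. A} 308 (1983).

\bibitem{Ba} Baba, Bers' simultaneous uniformization and the intersection of Poincar\'e holonomy varieties, arXiv:2103.04499.

\bibitem{BCLM} Bassom, Clarkson, Law and McLeod, Application of uniform asymptotics to the second Painlev\'e transcendent, {\it Arch. Rational Mech. Anal.} 143 (1998).

\bibitem{BD} Beilinson and Drinfeld, Opers, arXiv:math/0501398.

\bibitem{BW} Budur and Wang, Absolute sets and the decomposition theorem, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

\bibitem{DW} Dimakis and Wentworth, Discreteness of real $\mathrm{SL}_n$-opers, arXiv:2610.07453.

\bibitem{Do} Donaldson, Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles, {\it Proc. London Math. Soc.} 50 (1985).

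\bibitem{Du} Dumas, Skinning maps are finite-to-one, {\it Acta Math.} 215 (2015).

\bibitem{DK} Dumas and Kent, Bers slices are Zariski dense, {\it J. Topol.} 2 (2009).

\bibitem{DFKMMN} Dumitrescu, Fredrickson, Kydonakis, Mazzeo, Mulase and Neitzke, From the Hitchin section to opers through nonabelian Hodge, {\it J. Differential Geom.} 117 (2021).

\bibitem{GM} Gelfand and MacPherson, Geometry in Grassmannians and a generalization of the dilogarithm, {\it Adv. Math.} 44 (1982).

\bibitem{Go} Goldman, The symplectic nature of fundamental groups of surfaces, {\it Adv. Math.} 54 (1984).

\bibitem{KN} Kempf and Ness, The length of vectors in representation spaces, in {\it Algebraic Geometry}, Lecture Notes in Math. 732, Springer, 1979.

\bibitem{Ko} Kostant, Lie group representations on polynomial rings, {\it Amer. J. Math.} 85 (1963).

\bibitem{LLLZ} Long, Li, Liu and Zhao, Real solutions of the first Painlev\'e equation with large initial data, arXiv:1612.01350.

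\bibitem{S91} Simpson, {\it Asymptotic Behavior of Monodromy}, Lecture Notes in Math. 1502, Springer, 1991.

\bibitem{S93} Simpson, Subspaces of moduli spaces of rank one local systems, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 26 (1993).

\bibitem{S94} Simpson, Moduli of representations of the fundamental group of a smooth projective variety I, II, {\it Publ. Math. IH\'ES} 79 and 80 (1994).

\bibitem{S97} Simpson, The Hodge filtration on nonabelian cohomology, in {\it Algebraic Geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. 62, Part 2, 1997.

\bibitem{S10} Simpson, Iterated destabilizing modifications for vector bundles with connection, in {\it Vector Bundles and Complex Geometry}, Contemp. Math. 522, 2010.

\end{thebibliography}

\end{document}
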